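\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\hd}[1]{\bigskip\centerline{\Large\bf #1}\medskip}
\newcommand{\sub}[1]{\medskip\noindent{\bf #1}\smallskip}
\newcommand{\st}[2]{\medskip{\sc #1.} {\em #2}\medskip}
\newcommand{\pf}{{\it Proof.} }
\newcommand{\qed}{\hfill$\square$\medskip}
\begin{document}

\centerline{\Large\bf Measure-theoretic Rigidity of Smooth}
\smallskip
\centerline{\Large\bf One-dimensional Mappings}
\bigskip
\centerline{Claude. Autonomous unpublished manuscript}

\hd{Abstract}

We study smooth interval mappings with power law critical points and an absolutely continuous invariant probability measure of positive entropy. No growth or recurrence condition is imposed on the critical orbits. We show that the invariant density is Lipschitz outside a set of arbitrarily small measure. We deduce that every measure-theoretic isomorphism between two such mappings is a smooth conjugacy, unless both are critically finite and piecewise affine in a suitable coordinate. In particular, distinct real quadratic mappings with mixing absolutely continuous measures are never isomorphic.

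\hd{Contents}

\noindent \S1 Introduction.

\noindent \S2 The Markov Structure of a Stochastic Mapping.

\S2.1 Pull-backs and distortion.

\S2.2 The dual space.

\S2.3 An induced Markov mapping.

\S2.4 Deep excursions are rare.

\noindent \S3 The Invariant Density of a Stochastic Mapping.

\S3.1 The regularity of the density.

\S3.2 The $C^r$-classification.

\hd{\S1 Introduction}

{\bf Measurable classification.} A rigidity theorem says that a weak equivalence between two dynamical systems is in fact a smooth one. Jiang [J] showed that a topological conjugacy between two geometrically finite mappings is smooth when it preserves the scaling function and the asymmetries. Martens and de Melo [MM] and Li and Shen [LS] obtained smoothness from the eigenvalues at periodic points for unimodal mappings whose critical orbit may be infinite. Alves, Pinheiro and Pinto [APP] obtained it from smoothness at one point. All these results begin with a homeomorphism.

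Ergodic theory offers a weaker equivalence. An \underline{isomorphism} from $(f,\mu)$ to $(g,\nu)$ is a measurable bijection $h$ between invariant sets of full measure such that $h_*\mu=\nu$ and $h\circ f=g\circ h$. It need not respect order or topology.

If one passes to natural extensions, there is no rigidity. Ledrappier [L] proved that the natural extension of a mixing absolutely continuous measure of positive entropy is Bernoulli, so it remembers only the entropy. The non-invertible system has a further invariant, the Jacobian of the measure [PW]. Shub and Sullivan [SS] used it to pass from measurable to smooth conjugacies of expanding circle mappings, and Sullivan [S] proved measurable rigidity for nonlinear conformal repellers. Bruin and Hawkins [BH] studied which smooth mappings are isomorphic to one-sided Bernoulli shifts.

For an expanding mapping the invariant density is smooth, and so is the Jacobian. With critical points the density has a spike at every postcritical point. When a critical orbit is dense, the density is unbounded on every subinterval of its support. The spikes were described by Ruelle [R] for Misiurewicz mappings and by Baladi and Smania [BS] under a slow recurrence condition. These descriptions depend on exponential growth of the derivative along the critical orbit.

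\medskip
{\bf What this paper proves.} We establish measurable rigidity with no such condition.

Let $M$ be a compact interval and let $3\le r\le\infty$ or $r=\omega$. We consider $C^1$ mappings $f:M\to M$ with finitely many critical points which are $C^r$ away from those points. Near each critical point $c$ we require
\[ |f(x)-f(c)|=|\phi_c(x)|^{\gamma_c}, \]
where $\gamma_c>1$ is real and $\phi_c$ is a local $C^r$ diffeomorphism vanishing at $c$. The point $c$ may be a turning point or an inflection point.

We call $(f,\mu)$ a \underline{stochastic mapping} of class $C^r$ if $\mu$ is an ergodic absolutely continuous invariant probability measure of positive entropy whose support $X$ contains no neutral periodic orbit. For example, almost every real quadratic mapping with bounded critical orbit and no attracting cycle is stochastic [Ly]. The support is a cycle of intervals $X_0,\dots,X_{p-1}$ (see \S2.1). We write $\rho$ for the density of $\mu$ and $|\cdot|$ for Lebesgue measure.

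\st{Theorem A}{Suppose $(f,\mu)$ is a stochastic mapping. For every $\varepsilon>0$ there is a compact set $K\subset X$ with $|X\setminus K|<\varepsilon$ on which $\rho$ is Lipschitz.}

The \underline{Jacobian} of $\mu$ is $J_f(x)=\rho(f(x))\,|f'(x)|/\rho(x)$.

\st{Corollary A1}{Outside a set of arbitrarily small measure, $\rho$ and $J_f$ coincide on $X$ with $C^1$ functions.}

Let $P_f$ be the union of the forward orbits of the critical points in $X$ and of the endpoints of the $X_i$, these points included. We call $f$ \underline{linearizable} if $P_f$ is finite and there is a coordinate $\psi$ on $X$ with two properties. It is continuous and increasing, and a $C^r$ diffeomorphism on each component of $X\setminus P_f$. In this coordinate $f$ is affine on each component of $X\setminus f^{-1}(P_f)$. The main result is the following.

\st{Theorem B}{Suppose $(f,\mu)$ and $(g,\nu)$ are stochastic mappings of class $C^r$ and $f$ is not linearizable. Then every isomorphism between them agrees almost everywhere with a mapping $h$ which sends each $X_i$ homeomorphically onto an interval of the cycle of $g$ and is a $C^r$ diffeomorphism outside a finite set. If the supports contain no inflection critical point, then $h$ is a $C^r$ diffeomorphism on the interior of each $X_i$.}

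The exception is needed. Itineraries identify the mapping $1-2x^2$ with the one-sided $(\frac12,\frac12)$ Bernoulli shift. Exchanging the two symbols gives an automorphism which does not come from a homeomorphism.

\st{Corollary B1}{The conclusion of Theorem B holds for every measurable conjugacy between the supports which preserves Lebesgue null sets in both directions.}

\st{Corollary B2}{Two stochastic mappings of class $C^r$ are isomorphic if and only if either they are conjugate as in Theorem B, or both are linearizable and the associated finite one-sided Markov chains are isomorphic.}

Finite one-sided Markov chains were classified by Ashley, Marcus and Tuncel [AMT]. So the isomorphism problem for stochastic mappings reduces completely to their smooth classification. In the standard families the measure-preserving system determines the parameters.

\st{Theorem C}{Suppose $f(x)=1-a|x|^\gamma$ and $g(x)=1-b|x|^\beta$ are stochastic with mixing measures, where $0<a<2$, $0<b\le2$ and $\gamma,\beta>1$. If they are isomorphic, then $a=b$ and $\gamma=\beta$.}

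The main new estimate is Proposition 3. Between two full returns to a fixed interval, an orbit enters the $j$-th critical neighborhood in a certain nested sequence with probability exponentially small in $j$. This holds however long the orbit is trapped near the critical set. Nice intervals, their children, and inducing by univalent returns are standard tools; see [RL] and [PR]. The use of the Jacobian is taken from [SS], and the magnification at a density point follows [S] and [MM].

Our proof of Theorem A uses the finiteness of $\mu$, and we leave the following open.

\st{Question 1}{Does Corollary B1 extend to mappings which are conservative for Lebesgue measure but have no absolutely continuous invariant probability measure?}

\hd{\S2 The Markov Structure of a Stochastic Mapping}

Fix a stochastic mapping $(f,\mu)$. Extending $f$ to a larger interval as a $C^3$ mapping of the same kind, we may assume that $X$ and the critical points lie in the interior of $M$ and that $f(\partial M)\subset\partial M$. Let $d$ be the number of critical points.

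The natural extension is the space of full orbits $\hat x=(x_n)_{n\in\mathbb Z}$, with the shift $\hat f$ and the ergodic measure $\hat\mu$. To \underline{project} a measure on this space is to take its image under $\hat x\mapsto x_0$. The letters $C$, $\tau>0$ and $\theta\in(0,1)$ denote constants which may change from line to line.

\sub{\S2.1 Pull-backs and distortion.}

A \underline{pull-back} of order $n$ of an open interval $V$ is a component $W$ of $f^{-n}(V)$. Its \underline{chain} is $W^0=W,\dots,W^n=V$, where $W^s$ is the pull-back of order $n-s$ containing $f^s(W)$. It is \underline{univalent} if $W^0,\dots,W^{n-1}$ contain no critical point. In that case the inverse $\alpha:V\to W$ of $f^n$ is a \underline{branch} over $V$. An interval $I$ is \underline{$\tau$-well inside} $V$ if both components of $V\setminus I$ have length at least $\tau|I|$.

We use three known facts.

\smallskip
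(F1) ([L]; see also [D].) The Lyapunov exponent $\int\log|f'|\,d\mu$ is positive. For almost every $\hat x$, some neighborhood of $x_0$ has univalent pull-backs of all orders along $\hat x$. The density $\rho$ is bounded below on some interval.

\smallskip
It follows that $X$ is a finite union of intervals, that $\mu$ is equivalent to Lebesgue measure on $X$, and that $f|X$ is transitive. By the structure of transitive piecewise monotone mappings [Ru], $X=X_0\cup\dots\cup X_{p-1}$, where the $X_i$ are closed intervals with disjoint interiors, $f(X_i)=X_{i+1\bmod p}$, and
\begin{equation}\label{onto}
\text{every subinterval of an $X_i$ is mapped onto each $X_j$ by some iterate.}
\end{equation}
Periodic points are dense in $X$ and are all hyperbolic repelling. Some $X_i$ contains a turning point in its interior.

\smallskip
(F2) ([SV, Theorem D].) A critical point which is not in the basin of a periodic attractor has a neighborhood $N$ such that $f^{n+1}$ has negative Schwarzian derivative at $x$ whenever $f^n(x)\in N$.

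\smallskip
Apply this to a critical point in $X$, and choose an open interval $V_0\subset N\cap X$ whose closure has no critical point. Let $\alpha$ be a branch over $V\subset V_0$. Then $\beta=\alpha\circ(f|V)^{-1}$ has positive Schwarzian derivative, so $|\beta'|^{-1/2}$ is concave. Hence
\begin{equation}\label{koebe}
\Big|\frac{\alpha''(y)}{\alpha'(y)}\Big|\le\frac{C_0}{\dist(y,\partial V)},
\end{equation}
with $C_0$ independent of $V$ and $\alpha$. In particular, if $I$ is $\tau$-well inside $V$, then $\alpha$ has bounded distortion on $I$ and $\alpha(I)$ is $\tau'$-well inside $\alpha(V)$. The bounds depend only on $\tau$.

\smallskip
(F3) For each $\tau>0$ there is $\tau'>0$ with the following property. Suppose $W^0,\dots,W^n$ is a chain, $W^0,\dots,W^{n-1}$ are pairwise disjoint, and $I$ is $\tau$-well inside $W^n$. Then every component of $f^{-n}(I)\cap W^0$ is $\tau'$-well inside $W^0$.

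\smallskip
This is the macroscopic Koebe principle [MS, Chapter IV]. One applies the cross-ratio inequality between the at most $d$ members of the chain containing critical points, and the power law at those members.

\sub{\S2.2 The dual space.}

Let $V\subset V_0$ be an open interval. Its \underline{dual space} $\Omega_V$ is the set of sequences $V=V^{(0)},V^{(1)},\dots$ in which each term is a univalent pull-back of order one of the preceding term. Let $G_V$ be the set of $\hat x$ such that $x_0\in V$ and all pull-backs of $V$ along $\hat x$ are univalent. We identify $G_V$ with $V\times\Omega_V$.

\st{Proposition 1}{For every Borel set $\Gamma\subset\Omega_V$, the projection of $\hat\mu|V\times\Gamma$ has a density $\rho_\Gamma$ which is either zero, or positive and locally Lipschitz with
\[ |(\log\rho_\Gamma)'(y)|\le C_0/\dist(y,\partial V). \]}

\pf Fix a compact interval $V'\subset V$. The sets of $\hat x$ along which $V$ has a univalent pull-back of order $n$ decrease to $G_V$. Approximating $\Gamma$ by unions of cylinders, we find families $\mathcal A_n$ of branches of order $n$ such that the sets
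\[ H_n=\{\hat x: x_{-n}\in\alpha(V')\text{ for some }\alpha\in\mathcal A_n\} \]
converge to $V'\times\Gamma$ in measure. By \eqref{koebe}, $|\alpha(V')|\le C/|Df^n(x_{-n})|$, and the right side tends to zero for almost every $\hat x$. So we may also assume that $\max_{\alpha\in\mathcal A_n}|\alpha(V')|\to0$.

The projection of $\hat\mu|H_n$ has density $\sum_{\alpha\in\mathcal A_n}(\rho\circ\alpha)|\alpha'|$. Replace $\rho$ on each $\alpha(V')$ by its mean. These intervals are disjoint and their lengths tend to zero, so the change tends to zero in $L^1$. The resulting function $\varphi$ is a nonnegative combination of the $|\alpha'|$. By \eqref{koebe} it satisfies $|\varphi'(y)|\le C_0\varphi(y)/\dist(y,\partial V)$. This inequality passes to $L^1$ limits. \qed

By (F1) we can fix $V\subset V_0$ with $\hat\mu(G_V)>0$. By Proposition 1, $\hat\mu(G_U)>0$ for every open interval $U\subset V$.

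\sub{\S2.3 An induced Markov mapping.}

\st{Proposition 2}{There are an interval $U=(a,b)\subset V$ and an increasing sequence $(u_k)_{k\in\mathbb Z}$ tending to $a$ and $b$ such that the intervals $I_k=(u_k,u_{k+1})$ have the following properties.

{\rm(a)} For $n\ge1$, none of $f^n(a)$, $f^n(b)$, $f^n(u_k)$ lies in $U$.

{\rm(b)} The ratios $|I_{k+1}|/|I_k|$ are bounded away from $0$ and $\infty$.

{\rm(c)} For all but finitely many $k$, an iterate $f^{n_k}$ maps $I_k$ diffeomorphically, with uniformly bounded distortion, onto one of two fixed intervals $I^\pm\subset X$. The intervals $f^s(I_k)$, $0\le s\le n_k$, avoid a fixed neighborhood of the critical set. The orbits of the endpoints of $I^\pm$ avoid $U$.}

\pf The set $P_f$ contains only finitely many periodic orbits. Choose distinct periodic orbits $O,O'\subset X$ outside it. The preimages in $X$ of each are dense by \eqref{onto}, and their orbits avoid the critical points.

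Choose a non-periodic preimage $a\in V$ of $O$. Choose an interval $V_1\subset V$ around $a$ which contains no other point of the orbit of $a$ and no point of $O'$. Take a preimage of $O'$ in $V_1$, and let $b$ be a point of its orbit in $V_1$ nearest to $a$. Say $a<b$; the other case is symmetric. Then $f^n(a)$ and $f^n(b)$ lie outside $[a,b]$ for all $n\ge1$. Consequently any two pull-backs of $U=(a,b)$ are nested or disjoint.

Let $z=f^m(a)\in O$. Points whose orbits avoid $U$ accumulate at $z$ from both sides. Otherwise $z$ would be an endpoint of a component of $\bigcup_{n\ge0}f^{-n}(U)$. Such a component is a pull-back of $U$, so $O$ would meet $\partial U$.

Choose such a point $w$ very close to $z$, on the side onto which $f^m$ maps a right neighborhood of $a$. Let $q$ be twice the period of $z$. For $k\ge1$, let $u_{-k}$ be the preimage of $w$ under $f^{m+kq}$ along the orbit of $a$. Define $u_k$ for $k\ge0$ in the same way near $b$. The orbits of $a$ and $b$ are finite, avoid the critical set, do not return to $[a,b]$, and end on repelling cycles. Linearizing $f^q$ at $z$, and likewise at $O'$, gives (a), (b) and (c). The intervals $I^\pm$ are fundamental domains at the two cycles. \qed

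By (b), the $I_k$ are uniformly well inside $U$. By (a),
\begin{equation}\label{nice}
\text{a pull-back of $U$ of positive order which meets $U$ lies in a single $I_k$.}
\end{equation}
If two pull-backs of $U$ meet, the one of higher order is therefore contained in the other.

Put $G=G_U$. Call $n\ge1$ a \underline{Markov time} of $y\in X$ if $y$ lies in a univalent pull-back of $U$ of order $n$. If $\hat f^n\hat x\in G$ and $n\ge1$, then $n$ is a Markov time of $x_0$. So almost every $y\in X$ has infinitely many Markov times $R_1(y)<R_2(y)<\cdots$. Denote the corresponding pull-backs by $W_1(y)\supset W_2(y)\supset\cdots$, and put $R=R_1$. By \eqref{nice},
\[ R_{k+1}(y)=R_k(y)+R(f^{R_k(y)}(y)), \]
and $R(x_0)$ is the first return time to $G$ of $\hat x\in G$.

Let $\mu_U$ be the projection of $\hat\mu|G$. It is invariant and ergodic for the Markov mapping $f^R:U\to U$, and $R$ is $\mu_U$-integrable by Kac's formula. By Proposition 1, the density of $\mu_U$ is positive, and the ratio of its values at any two points of the same $I_k$ is uniformly bounded. The ergodic theorem gives
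\begin{equation}\label{linear}
R_k(y)=O(k)\quad\text{for almost every }y\in X.
\end{equation}
By \eqref{koebe} and \eqref{nice}, $W_{k+1}(y)$ is uniformly well inside $W_k(y)$. With $L=\max|f'|>1$ we obtain
\begin{equation}\label{size}
|U|L^{-R_k(y)}\le|W_k(y)|\le C\theta^k,\qquad \dist(y,\partial W_k(y))\ge\tau|W_{k+1}(y)|.
\end{equation}

\sub{\S2.4 Deep excursions are rare.}

A \underline{child} at a critical point $c$ is a pull-back $Y\ni c$ of $U$, of order $N\ge1$, such that $Y^1,\dots,Y^{N-1}$ contain no critical point. The children at $c$ are nested. List them as $Y_1(c)\supset Y_2(c)\supset\cdots$, with orders $N_1(c)<N_2(c)<\cdots$. If there are only finitely many, the remaining $Y_j(c)$ are empty. Define
\[ A_j(c)=\{y\in X: f^t(y)\in Y_j(c)\text{ for some }0\le t<R(y)\}. \]

\st{Proposition 3}{There are $C$ and $\theta<1$ such that $\mu_U(A_j(c))\le C\theta^j$ for all $j$ and $c$.}

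\pf We may assume that $c$ has infinitely many children, and we drop $c$ from the notation. We ignore sets of measure zero.

\smallskip
{\it Step 1. The numbers $\varepsilon_j=\sup_k|A_j\cap I_k|/|I_k|$ tend to zero.}

The set $f^{N_j}(Y_{j+1})$ lies in a pull-back of $U$ of positive order which contains $f^{N_j}(c)\in U$. By \eqref{nice},
\begin{equation}\label{child}
f^{N_j}(Y_{j+1})\text{ lies in the interval $I_k$ containing }f^{N_j}(c).
\end{equation}
By \eqref{koebe} and (F3), $Y_{j+1}$ is uniformly well inside $Y_j$. Hence the $Y_j$ shrink to $c$. Since $R$ is finite almost everywhere, $|A_j|\to0$. This settles any finite set of indices $k$.

For the other indices use Proposition 2(c). Let $x\in I_k$ and $z=f^{n_k}(x)\in I^\pm$. The interval $W_1(z)$ contains no endpoint of $I^\pm$, so it pulls back univalently to $x$. Thus $R(x)\le n_k+R(z)$. For large $j$, independently of $k$, the orbit of $x$ avoids $Y_j$ up to time $n_k$. So $x\in A_j$ implies $z\in A_j$, and $|A_j\cap I_k|/|I_k|\le C|A_j|$.

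\smallskip
{\it Step 2. Decomposition of $A_j\cap U$.}

Fix $j$ and write $Y=Y_j$, $N=N_j$. Let $x\in A_j\cap U$, and let $t$ be the first time its orbit enters $Y$. Put $n=t+N$, and let $Q$ be the pull-back of $U$ of order $n$ containing $x$. Then $Q^t=Y$, and $Q$ lies in a single $I_k$.

The intervals $Q^0,\dots,Q^t$ are pairwise disjoint. Indeed, if $Q^s$ met $Q^{s'}$ with $s<s'\le t$, it would be contained in $Q^{s'}$, and $x$ would enter $Y$ at time $s+t-s'<t$. In particular, all points of $Q$ first enter $Y$ at time $t$.

A Markov time $\le t$ of one point of $Q$ would be a Markov time of all its points, including $x$. So $R>t$ on $Q$. Thus $A_j\cap U$ is a disjoint union of such intervals $Q$.

\smallskip
{\it Step 3. A definite proportion of each $Q$ lies outside $A_{j+1}$.}

Let $E$ be the set of points $f^{n-s}(c')$, where $0\le s\le t$ and $c'\in Q^s$ is critical. It has at most $d$ points. It contains $f^N(c)$ and all critical values of $f^n|Q$. Call an index $k$ bad if the closure of $I_{k-1}\cup I_k\cup I_{k+1}$ meets $E$, and good otherwise. There are at most $4d$ bad indices.

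The mapping $f^n|Q$ has at most $2^d$ intervals of monotonicity. So the preimage in $Q$ of the bad intervals $I_k$ has at most $m=4d\,2^d$ components. Each of them is $\tau$-well inside $Q$, with $\tau$ independent of $j$ and $Q$. To see this, apply \eqref{koebe} to the branch $U\to Y^1$, and then (F3) to the chain $Q^0,\dots,Q^{t+1}$.

List these components from left to right, with lengths $\ell_1,\ell_2,\dots$, and let $\ell_0$ be the measure of their complement in $Q$. Then $\tau\ell_i\le\ell_0+\dots+\ell_{i-1}$ for $i\ge1$. Hence
\[ \ell_0\ge\eta|Q|,\qquad \eta=(1+1/\tau)^{-m}. \]

The complement is made of components $P$ of $f^{-n}(I_k)\cap Q$ with $k$ good. The branch $I_k\to P$ extends over $(u_{k-1},u_{k+2})$. By \eqref{koebe} and Proposition 2(b), its distortion is bounded by a constant $K_0$. We claim that
\begin{equation}\label{renew}
x\in P\cap A_{j+1}\quad\Longrightarrow\quad f^n(x)\in A_{j+1}.
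\end{equation}
The orbit of $x$ does not enter $Y_{j+1}$ before time $t$. It does not enter at time $t$, by \eqref{child}, because $k$ is good. Nor does it enter at a time strictly between $t$ and $n$: the intervals $Y^1,\dots,Y^{N-1}$ have lower order than $Y$ and do not contain $c$, so they are disjoint from $Y$. Finally, $W_1(f^n(x))\subset I_k$ pulls back univalently to $x$, so $R(x)\le n+R(f^n(x))$. This proves \eqref{renew}.

It follows that $|P\cap A_{j+1}|\le K_0\varepsilon_{j+1}|P|$. By Step 1, $|Q\setminus A_{j+1}|\ge\eta|Q|/2$ for large $j$. The density of $\mu_U$ varies by a uniformly bounded factor on $Q$, and $A_{j+1}\subset A_j$. Summing over $Q$ gives $\mu_U(A_{j+1})\le\theta\mu_U(A_j)$ for all large $j$. \qed

\hd{\S3 The Invariant Density of a Stochastic Mapping}

\sub{\S3.1 The regularity of the density.}

We split $\rho$ according to the time at which the whole past of an orbit becomes univalent. For almost every $\hat x$, the first positive time at which $\hat x$ enters $G$ is a Markov time of $x_0$. For $k\ge0$, let $H_k$ be the set where this time is $R_{k+1}(x_0)$. Let $\varphi_k$ be the density of the projection of $\hat\mu|H_k$. Then
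\[ \rho=\sum_{k\ge0}\varphi_k\quad\text{almost everywhere.} \]

\st{Lemma A1}{The functions $\varphi_k$ can be chosen so that, whenever $y'\in W_{k+2}(y)$,
\[ |\varphi_k(y)-\varphi_k(y')|\le C\varphi_k(y)\,\frac{|y-y'|}{|W_{k+2}(y)|}. \]}

\pf Let $W=W_{k+1}(y)$ and $n=R_{k+1}(y)$, and let $\alpha:U\to W$ be the branch. The first $k+1$ Markov times are constant on $W$.

Suppose $x_0\in W$ and $\hat f^n\hat x\in G$. Whether $\hat x$ enters $G$ at an earlier Markov time depends only on the pull-backs of $U$ from that time. These are determined by the component of $\hat f^n\hat x$ in $\Omega_U$. So $\hat f^n$ maps $H_k\cap\{x_0\in W\}$ onto a set $U\times\Gamma$, and we may take $\varphi_k(\alpha(z))=\rho_\Gamma(z)/|\alpha'(z)|$.

The interval $D=f^n(W_{k+2}(y))$ is uniformly well inside $U$. On $D$ the logarithmic derivatives of $|\alpha'|$, and of $\rho_\Gamma$ unless it vanishes, are at most $C/|D|$. Also $\alpha$ has bounded distortion there. The inequality follows. \qed

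\st{Lemma A2}{There is $\theta<1$ such that, for almost every $y\in X$, $\varphi_k(y)\le\theta^{k^2}$ for all large $k$.}

\pf For $k\ge1$, let $S_k$ be the set of $y\in X$ such that $R_{k+1}(y)\le k^2$ and $W_k(y)$ contains none of the points
\[ f^{N_j(c)-s}(c),\qquad c\text{ critical},\quad j\le k^2,\quad 0\le s\le\min(k^2,N_j(c)). \]
There are $O(k^4)$ such points, and $|W_k(y)|\le C\theta^k$. By \eqref{linear} and the Borel--Cantelli lemma, almost every $y$ lies in $S_k$ for all large $k$.

Let $\hat x\in H_k$ with $x_0\in S_k$, and write $R_i=R_i(x_0)$. Then $x_{R_k}\in U$ but $\hat f^{R_k}\hat x\notin G$. Pull $U$ back along $\hat x$ from time $R_k$, and stop at the first pull-back containing a critical point $c$. Since $R_k$ is a Markov time, this happens at a time $-n<0$. That pull-back is a child $Y_j(c)$, with $N_j(c)=n+R_k$ and $f^n(c)\in W_k(x_0)$. The definition of $S_k$ forces $j>k^2$.

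The orbit $\hat x$ does not visit $G$ at any time $s$ with $-n<s\le0$. If it did, the pull-back at time $s$ would lie in $U$ by \eqref{nice}, and none of its further pull-backs could contain $c$. By the definition of $H_k$, there is no visit at a time $0<s<R_{k+1}$ either.

So if $s_0\le-n$ is the last visit to $G$ before time $R_{k+1}$, then $R(x_{s_0})=R_{k+1}-s_0$, and
\[ x_{s_0}\in A_j(c)\subset A_{k^2}(c). \]
Let $Z_k$ be the image of $G\cap\{x_0\in\bigcup_cA_{k^2}(c)\}$ under the first return mapping to $G$. We have shown that $\hat f^s\hat x\in Z_k$ for some $1\le s\le k^2$. By Proposition 3,
\[ \int_{S_k}\varphi_k\le k^2\hat\mu(Z_k)\le Ck^2\theta^{k^2}. \]
Thus the set of $y\in S_k$ with $\varphi_k(y)>\theta^{k^2/2}$ has measure at most $Ck^2\theta^{k^2/2}$. Apply the Borel--Cantelli lemma again and replace $\theta$ by $\theta^{1/2}$. \qed

\st{Theorem A}{For every $\varepsilon>0$ there is a compact set $K\subset X$ with $|X\setminus K|<\varepsilon$ on which $\rho$ is Lipschitz.}

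\pf Let $K_m$ be the set of $y\in X$ where $\rho=\sum\varphi_k$ and
\[ R_k(y)\le mk\quad(k\ge1),\qquad \varphi_k(y)\le m\theta^{k^2}\quad(k\ge0). \]
By \eqref{linear} and Lemma A2, these sets increase to a set of full measure. It suffices to show that $\rho$ is Lipschitz on each $K_m$.

Let $y\ne y'$ be in $K_m$, and let $k\ge0$ be least with $y'\notin W_{k+2}(y)$. By \eqref{size},
\[ |y-y'|\ge\tau|W_{k+3}(y)|\ge\tau|U|L^{-m(k+3)}. \]
Use Lemma A1 for the terms of index $i<k$, and the bound on $\varphi_i$ for the others:
\[ |\rho(y)-\rho(y')|\le Cm\sum_{i<k}\theta^{i^2}L^{m(i+2)}\,|y-y'|+2m\sum_{i\ge k}\theta^{i^2}. \]
The first sum is bounded independently of $k$. The second is at most a constant depending on $m$ times $L^{-m(k+3)}$. So both terms are $O(|y-y'|)$. \qed

{\it Proof of Corollary A1.} A Lipschitz function on a subset of the line agrees with a $C^1$ function outside a set of arbitrarily small measure [F, 3.1.16]. This gives the statement for $\rho$. The statement for $J_f$ follows because $\rho>0$ almost everywhere on $X$ and $f$ is a local $C^3$ diffeomorphism outside a finite set. \qed

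\sub{\S3.2 The $C^r$-classification.}

By Corollary A1, $\log\rho$ has an approximate derivative $A$ almost everywhere on $X$. The approximate derivative of $\log J_f$ is
\[ B=(A\circ f)\,f'+\frac{f''}{f'}-A. \]
We shall show that $f$ is linearizable if $B=0$ almost everywhere, and that isomorphisms are smooth otherwise.

We need one consequence of \S2. Almost every $\hat x$ enters $G$ at some positive time. Applying \eqref{koebe} at that time gives $\delta_f(\hat x)>0$ such that all branches $\alpha$ along $\hat x$ are defined on the $\delta_f(\hat x)$-neighborhood of $x_0$, and satisfy $|\alpha''/\alpha'|\le1/\delta_f(\hat x)$ there.

\st{Lemma B1}{Let $K\subset X$ and a set $Z$ of full orbits have positive measure. There are an orbit $\hat x$ with $x_0\in K$, times $n_i\to\infty$ with $\hat f^{n_i}\hat x\in Z$, and an interval $T$ such that $x_{n_i}$ converges to the midpoint of $T$ and the following holds. The branches $\alpha_i$ over $T$ with $\alpha_i(x_{n_i})=x_0$ exist, $\alpha_i''/\alpha_i'$ is uniformly bounded, $\alpha_i'\to0$ uniformly, and $|T\setminus\alpha_i^{-1}(K)|\to0$.}

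\pf Shrink $Z$ so that $\delta_f$ is bounded below on it. Choose $\hat x$ which visits $Z$ infinitely often, such that $x_0$ is a density point of $K$ and $|Df^n(x_0)|\to\infty$. Pass to a subsequence along which $x_{n_i}$ converges. The last assertion follows from the density of $K$ at $x_0$ and bounded distortion. \qed

The next lemma carries information from one interval to the whole support. By a \underline{lap} of $f^n$ in an interval we mean a closed piece cut out by the critical points of $f^n$.

\st{Lemma B2}{Let $T\subset X$ be an open interval. For each $j$ there are a compact interval $T'\subset T$ and an integer $n$ with $f^n(T')=X_j$. Every interior point $y$ of $X_j$ has a preimage $x\in T'$ near which $f^n$ is a homeomorphism. If $X$ has no inflection critical point, then $f^n$ is a diffeomorphism near $x$.}

\pf The first assertion is \eqref{onto}. The function $f^n-y$ is piecewise strictly monotone and takes both signs on $T'$. Let $x$ be a point where it changes sign. The first $n$ points of the orbit of $x$ cannot include a turning point. \qed

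We also use the linearization theorem of Koenigs and Sternberg [St]: a $C^r$ mapping of the line is $C^r$ linearizable at a hyperbolic repelling fixed point. A $C^1$ germ commuting with a linear expansion is linear. Therefore
\begin{equation}\label{stern}
\text{a $C^1$ conjugacy between two such germs is of class $C^r$.}
\end{equation}

\st{Lemma B3}{If $B=0$ almost everywhere, then $f$ is linearizable. If in addition $X$ has no inflection critical point, then $f^m(c)$ is an endpoint of some $X_j$ for every critical point $c\in X$ and every $m\ge1$.}

\pf Iterating the identity $B=0$ gives, almost everywhere on $X$,
\begin{equation}\label{conn}
A=(A\circ f^n)\,Df^n+\frac{D^2f^n}{Df^n}.
\end{equation}
Apply Lemma B1 to a set $K$ of positive measure on which $A$ is bounded. On $\alpha_i^{-1}(K)$ we have $A=(A\circ\alpha_i)\alpha_i'+\alpha_i''/\alpha_i'$. Hence $T\subset X$ and $A$ is essentially bounded on $T$.

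Let $\psi_0$ be a $C^1$ diffeomorphism on $T$ such that $\log\psi_0'$ is a primitive of $A$. Choose a periodic point $z\in T$, of period $q$. By \eqref{conn}, $\psi_0\circ f^q\circ\psi_0^{-1}$ is affine near $\psi_0(z)$. By \eqref{stern}, after shrinking $T$ around $z$, we may assume that $\psi_0$ is $C^r$.

Take $T'$ and $n$ from Lemma B2. The images of the finitely many laps $\Delta$ of $f^n$ in $T'$ cover $X_j$. On $f^n(\Delta)$, equation \eqref{conn} says that $A=\psi''/\psi'$ almost everywhere, for $\psi=\psi_0\circ(f^n|\Delta)^{-1}$. This function is continuous on $f^n(\Delta)$ and is a $C^r$ diffeomorphism in its interior. So $A$ is locally bounded outside a finite set.

On the other hand, $A$ is unbounded near $y=f^m(c)$ whenever $c\in X$ is critical and $m\ge1$. Indeed, $y=f^N(x)$ for some $N$ and some $x\in T$ with $Df^N(x)=0$. If $A$ were bounded near $y$, then \eqref{conn} would make $D^2f^N/Df^N$ bounded near $x$, which is impossible. Hence the critical orbits in $X$ are finite.

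An endpoint of $X_j$ is the image of a turning point or of an endpoint of $X_{j-1}$. So it is postcritical or periodic, and $P_f$ is finite.

A point of $X\setminus P_f$ is the image of a point of $T$ under a local diffeomorphism $f^n$. Thus the equation $\psi''/\psi'=A$ has an increasing $C^r$ solution on each component of $X\setminus P_f$. The description on laps shows that this solution extends continuously to the endpoints. Joining the solutions gives a coordinate in which $f$ is piecewise affine, by \eqref{conn}. So $f$ is linearizable.

If $X$ has no inflection critical point, Lemma B2 shows that $A$ is bounded near every interior point of $X_j$. Such a point cannot be postcritical. \qed

\st{Lemma B4}{Suppose $B\ne0$ on a set of positive measure, and $h$ is an isomorphism from $(f,\mu)$ to a stochastic mapping $(g,\nu)$ of class $C^r$. Then on some interval of $X$, $h$ agrees almost everywhere with a $C^r$ diffeomorphism.}

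\pf Both $h$ and $h^{-1}$ preserve Lebesgue null sets in the supports. If $f$ is injective on a measurable set $E$, then $\mu(f(E))=\int_EJ_f\,d\mu$. This property determines $J_f$, so
\begin{equation}\label{jac}
J_g\circ h=J_f\quad\text{almost everywhere.}
\end{equation}

By Corollary A1 there are $C^1$ functions $\Phi,\Psi$ and a set $K$ of positive measure such that $J_f=\Phi$ and $\Phi'\ne0$ on $K$, and $J_g=\Psi$ on $h(K)$. The critical values of $\Psi$ form a null set, and $\Phi$ is a local diffeomorphism on $K$. So \eqref{jac} gives $\Psi'(h(x))\ne0$ for almost every $x\in K$.

Shrink $K$ so that it lies in one component of $\{\Phi'\ne0\}$ and $h(K)$ lies in one component of $\{\Psi'\ne0\}$. Then $h$ agrees on $K$ with the $C^1$ diffeomorphism $\phi=\Psi^{-1}\circ\Phi$.

We now magnify $K$ to an interval. Let $\rho_g$ be the density of $\nu$, and put $v=\rho/(\rho_g\circ h)$. Multiplying \eqref{jac} along an orbit gives
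\begin{equation}\label{cob}
\frac{|Dg^n(h(x))|}{|Df^n(x)|}=\frac{v(f^n(x))}{v(x)}.
\end{equation}
Remove a null set from $K$ so that this holds throughout $K$, with $0<v<\infty$. Let $\hat h$ be the induced isomorphism of the natural extensions. For large $m$ the set
\[ Z=\{\hat x:\ \delta_g(\hat h\hat x)\ge1/m,\ \ 1/m\le v(x_0)\le m\} \]
has positive measure. Apply Lemma B1 to $K$ and $Z$. Let $\beta_i$ be the branch of $g^{n_i}$ over the $1/m$-neighborhood of $h(x_{n_i})$ which sends that point to $h(x_0)$. Put
\[ \phi_i=\beta_i^{-1}\circ\phi\circ\alpha_i. \]

By \eqref{cob}, the numbers $|\phi_i'(x_{n_i})|$ are bounded away from $0$ and $\infty$. The functions $\log|\alpha_i'|$ and $\log|\beta_i'|$ are uniformly Lipschitz, and the oscillation of $\log|\phi'|$ on $\alpha_i(T)$ tends to zero. Hence, after shrinking $T$ about its midpoint, the $\phi_i$ are defined on $T$ for large $i$. A subsequence converges in $C^1$ to a diffeomorphism $\phi_\infty$.

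The conjugacy equation gives $h=\phi_i$ almost everywhere on $T\cap\alpha_i^{-1}(K)$. Since $|T\setminus\alpha_i^{-1}(K)|\to0$, we have $T\subset X$ and $h=\phi_\infty$ almost everywhere on $T$.

Choose a periodic point $z\in T$, of period $q$. By continuity, $\phi_\infty$ conjugates $f^q$ near $z$ to $g^q$ near $\phi_\infty(z)$. By \eqref{stern}, it is $C^r$ near $z$. \qed

\st{Theorem B}{If $f$ is not linearizable, every isomorphism from $(f,\mu)$ to a stochastic mapping $(g,\nu)$ of class $C^r$ agrees almost everywhere with a mapping $h$ which sends each $X_i$ homeomorphically onto an interval of the cycle of $g$ and is a $C^r$ diffeomorphism outside a finite set. If the supports contain no inflection critical point, then $h$ is a $C^r$ diffeomorphism on the interior of each $X_i$.}

\pf By Lemma B3, $B\ne0$ on a set of positive measure. This is the only use of the hypothesis on $f$. By Lemma B4 the isomorphism $h$ agrees almost everywhere with a $C^r$ diffeomorphism $\phi$ on an open interval $T\subset X$.

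Fix $j$, and take $T'$ and $n$ from Lemma B2. Then
\begin{equation}\label{push}
h\circ f^n=g^n\circ\phi\quad\text{almost everywhere on }T'.
\end{equation}
On the image of each lap $\Delta$, the mapping $h$ agrees almost everywhere with $g^n\circ\phi\circ(f^n|\Delta)^{-1}$. This function is continuous, and it is a local $C^r$ diffeomorphism outside a finite set. The images of the laps cover $X_j$. So $h|X_j$ has a piecewise continuous version with the same smoothness.

Each interior point $y$ of $X_j$ has a preimage $x\in T'$ near which $f^n$ is a homeomorphism. By \eqref{push}, the two one-sided limits of $h$ at $y$ equal $g^n(\phi(x))$. Thus $h$ has a continuous, piecewise strictly monotone version on $X_j$. It has no turning point, because $h$ is injective almost everywhere and preserves null sets. Hence it is a homeomorphism onto its image.

The intervals $h(X_j)$ have disjoint interiors, cover the support of $\nu$, are permuted cyclically by $g$, and satisfy \eqref{onto}. So they are the intervals of the cycle of $g$.

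Suppose the supports have no inflection critical point. Then $f^n$ is a diffeomorphism near the point $x$ above. By \eqref{push}, $g^n$ is injective near $\phi(x)$. So the first $n$ points of the orbit of $\phi(x)$ include no critical point, and $h$ is a $C^r$ diffeomorphism near $y$. \qed

{\it Proof of Corollary B1.} For such a conjugacy, $h_*\mu$ is a $g$-invariant probability measure equivalent to $\nu$. Since $\nu$ is ergodic, $h_*\mu=\nu$. \qed

{\it Proof of Corollary B2.} A conjugacy as in Theorem B preserves null sets, so the argument just given shows that it is an isomorphism. Conversely, if one of two isomorphic mappings is not linearizable, apply Theorem B to the isomorphism or to its inverse.

It remains to describe the Markov chain of a linearizable mapping. In the coordinate $\psi$, each component of $X\setminus f^{-1}(P_f)$ is mapped affinely onto a component of $X\setminus P_f$. The transfer operator therefore preserves the finite-dimensional simplex of densities which are constant on the components of $X\setminus P_f$. It has a fixed point there, which must be the density of $\mu$. So the itineraries with respect to the components of $X\setminus f^{-1}(P_f)$ form a finite Markov chain. They separate points by \eqref{onto}, and hence define an isomorphism. \qed

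\st{Theorem C}{Suppose $f(x)=1-a|x|^\gamma$ and $g(x)=1-b|x|^\beta$ are stochastic with mixing measures, where $0<a<2$, $0<b\le2$ and $\gamma,\beta>1$. If they are isomorphic, then $a=b$ and $\gamma=\beta$.}

\pf Mixing implies $p=1$. The interval $X$ has the turning point $0$ in its interior, so it contains the invariant interval $f([0,1])=[1-a,1]$. By \eqref{onto}, $X=[1-a,1]$, and so $a>1$. In the same way, the support for $g$ is $[1-b,1]$ and $b>1$.

Since $1<a<2$, the point $f^3(0)=1-a(a-1)^\gamma$ is interior to $X$. By Lemma B3, $B\ne0$ on a set of positive measure. The proof of Theorem B then shows that the isomorphism is a homeomorphism $h:[1-a,1]\to[1-b,1]$ which is a diffeomorphism in the interior.

We have $h(0)=0$. Also $g^3(0)=h(f^3(0))$ is interior, so $b<2$. Near $0$,
\[ |f^3(x)-f^3(0)|\asymp|x|^\gamma,\qquad |g^3(x)-g^3(0)|\asymp|x|^\beta. \]
As $h$ is a diffeomorphism at $0$ and at $f^3(0)$, we get $\gamma=\beta$.

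The mapping $f$ has a unique fixed point $z$ in the interior of $X$. It lies in $(0,1)$ and has eigenvalue $-\gamma(1-z)/z$. The same holds for $g$ at $h(z)$, and the two eigenvalues agree. Therefore $h(z)=z$, and $a=(1-z)/z^\gamma=b$. \qed

\hd{References}

{\small\parindent0pt\parskip3pt

[AMT] J. Ashley, B. Marcus and S. Tuncel, The classification of one-sided Markov chains, Ergodic Theory Dynam. Systems 17 (1997).

[APP] J. F. Alves, V. Pinheiro and A. A. Pinto, Explosion of smoothness for conjugacies between multimodal maps, J. London Math. Soc. 89 (2014).

[BH] H. Bruin and J. Hawkins, Rigidity of smooth one-sided Bernoulli endomorphisms, New York J. Math. 15 (2009).

[BS] V. Baladi and D. Smania, Linear response for smooth deformations of generic nonuniformly hyperbolic unimodal maps, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).

[D] N. Dobbs, On cusps and flat tops, Ann. Inst. Fourier 64 (2014).

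[F] H. Federer, Geometric Measure Theory, Springer, 1969.

[J] Y. Jiang, Dynamics of certain smooth one-dimensional mappings III: Scaling function geometry, arXiv:math/9201287.

[L] F. Ledrappier, Some properties of absolutely continuous invariant measures on an interval, Ergodic Theory Dynam. Systems 1 (1981).

[LS] S. Li and W. Shen, Smooth conjugacy between S-unimodal maps, Nonlinearity 19 (2006).

[Ly] M. Lyubich, Almost every real quadratic map is either regular or stochastic, Ann. of Math. 156 (2002).

[MM] M. Martens and W. de Melo, The multipliers of periodic points in one-dimensional dynamics, Nonlinearity 12 (1999).

[MS] W. de Melo and S. van Strien, One-Dimensional Dynamics, Springer, 1993.

[PR] F. Przytycki and J. Rivera-Letelier, Statistical properties of topological Collet--Eckmann maps, Ann. Sci. \'Ec. Norm. Sup\'er. 40 (2007).

[PW] W. Parry and P. Walters, Endomorphisms of a Lebesgue space, Bull. Amer. Math. Soc. 78 (1972).

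[R] D. Ruelle, Structure and $f$-dependence of the a.c.i.m. for a unimodal map $f$ of Misiurewicz type, Comm. Math. Phys. 287 (2009).

[RL] J. Rivera-Letelier, A connecting lemma for rational maps satisfying a no-growth condition, Ergodic Theory Dynam. Systems 27 (2007).

[Ru] S. Ruette, Chaos on the Interval, Amer. Math. Soc., 2017.

[S] D. Sullivan, Quasiconformal homeomorphisms in dynamics, topology, and geometry, Proc. ICM, Berkeley, 1986.

[SS] M. Shub and D. Sullivan, Expanding endomorphisms of the circle revisited, Ergodic Theory Dynam. Systems 5 (1985).

[St] S. Sternberg, Local $C^n$ transformations of the real line, Duke Math. J. 24 (1957).

[SV] S. van Strien and E. Vargas, Real bounds, ergodicity and negative Schwarzian for multimodal maps, J. Amer. Math. Soc. 17 (2004).
}
\end{document}
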